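# The sheared Boltzmann equation on the torus at every shear rate: global stability and the exact range of self-similarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duan, Liu and Shen proved global stability of the self-similar profile of the sheared Boltzmann equation for cutoff Maxwell molecules on $\mathbb T^3$, for small shear and data close to the profile. We prove global existence, exponential decay of the nonzero spatial modes, and the law of energy growth for every positive shear rate. The data may lie near any homogeneous density, or be arbitrarily inhomogeneous and sufficiently hot. Every decay rate below the collision frequency is attained, and no larger one holds. We then give a necessary and sufficient condition on the shear rate for a finite-energy self-similar profile to exist. When it holds, the solutions converge strongly to a dilate of the profile. It fails for large shear.

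## 1. Introduction

### 1.1 Setting

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, $\alpha>0$ and $Av=\alpha v_2e_1$. We study
$$\partial_tF+(e^{-\eta tA}v)\cdot\nabla_xF-\alpha v_2\partial_{v_1}F=Q(F,F),\qquad \eta\in\{0,1\}.\tag{1.1}$$
The case $\eta=0$ is the equation of Duan, Liu and Shen [11]. For $\eta=1$, the function $F(t,e^{-tA}y,w-Ay)$ solves the force-free Boltzmann equation near Couette flow, with Lees–Edwards boundary conditions. All our results hold in both cases.

As in [11], $Q$ is the operator for Maxwell molecules with a nonzero kernel $0\le B_0(\cos\vartheta)\le C|\cos\vartheta|$. Rescaling $t$ and $v$, **we take the collision frequency $\int B_0\,d\omega$ to be $1$**. In the $\sigma$-representation, $Q(g,h)=Q^+(g,h)-\rho_hg$, where $\rho_h=\int h\,dv$ and
$$\int\phi\,Q^+(g,h)\,dv=\iiint b\Big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\Big)\phi(v')g(v)h(v_*)\,d\sigma\,dv\,dv_*,$$
$$v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .$$
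The kernel $b\ge0$ is bounded and $\int_{S^2}b(e\cdot\sigma)d\sigma=1$. Only its even part affects $Q(F,F)$, so we take $b$ even. Then $Q^+$ is symmetric. Constants may depend on $b$ and $\alpha$ throughout.

Put
$$\gamma=\frac34\int_{S^2}b(e\cdot\sigma)\big(1-(e\cdot\sigma)^2\big)d\sigma\in(0,\tfrac34).$$
This is $2b_0$ in the notation of [11]. Define $a>0$, $\beta$ and $M_*$ by
$$\beta=\frac{\gamma a^2}3,\qquad \alpha=a(\gamma+2\beta),\qquad M_*=\frac3{3+2a^2}\begin{pmatrix}1+2a^2&-a&0\\-a&1&0\\0&0&1\end{pmatrix}.\tag{1.2}$$
A *profile* is a centered probability measure $G$ with $\int|v|^2dG=3$ that solves, in the weak sense,
$$-\nabla_v\cdot\big((\beta v+Av)G\big)=Q(G,G).\tag{1.3}$$
No exponent other than $\beta$ is possible here (see Section 6). Self-similar variables are denoted by
$$\widetilde F(t,x,v)=e^{3\beta t}F(t,x,e^{\beta t}v).$$

### 1.2 Previous results

For small $\alpha$, James, Nota and Velázquez [14] constructed profiles. Their uniqueness, regularity and stability were studied by Bobylev, Nota and Velázquez [7], by Duan and Liu [10], and, without cutoff, by Kepka [16]. Bobylev [5] gave an explicit range for existence, uniqueness and homogeneous attraction, which in our notation is $\alpha<\gamma/18$. The authors of [14] give a sufficient condition for existence at general $\alpha$. They remark in §4.3 that smallness is "probably not really needed" for simple shear.

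On $\mathbb T^3$, the best result known to us is [11, Theorem 1.1]. It assumes that $\alpha$ is small, and that $F_0-G$ and $\nabla_xF_0$ are small in $L^\infty$ with a large polynomial weight. It concludes that $\widetilde F$ stays close to $G$, that the nonzero modes decay at some small exponential rate, and that the rescaled energy converges exponentially. It does not identify a limit of $\widetilde F$.

More recently, Chang and Zhong [9] studied the sheared Vlasov–Poisson–Boltzmann system. Liu, Peng and Zou [17] allow large deformations, but their inhomogeneous result for simple shear concerns data near vacuum on $\mathbb R^3$.

### 1.3 New results

We work in
$$X=L^1(\mathbb R^3_v;C(\mathbb T^3_x)),\qquad\|F\|=\int\sup_x|F(x,v)|\,dv.$$
This norm is invariant under $F\mapsto\widetilde F$. A *datum* is a nonnegative $F_0\in X$ of total mass $1$. *Solutions* are mild solutions, continuous in time with values in $X$, that start from a datum. Write
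$$\bar F=\int F\,dx,\qquad f=F-\bar F.$$
We call a solution *relaxing* if it is global and $\|f(t)\|=O(e^{-\lambda t})$ for every $\lambda<1$.

For $0<\kappa\le\frac12$, let $\mathcal C_\kappa$ be the set of probability densities $H$ on $\mathbb R^3$ with $|\widehat H(k)|\le1-\kappa$ for $|k|\ge1$. Every probability density lies in some $\mathcal C_\kappa$, together with all densities sufficiently close to it in $L^1$.

**Theorem 1 (global stability).** *Let $\alpha>0$ be arbitrary.*

*(a) For each $\kappa$ there is $\varepsilon(\alpha,\kappa)>0$ such that every datum with $\bar F_0\in\mathcal C_\kappa$ and $\|f_0\|\le\varepsilon(\alpha,\kappa)$ has a unique global solution. It is nonnegative, and for every $\lambda<1$,*
$$\|f(t)\|\le C_{\alpha,\kappa,\lambda}\,e^{-\lambda t}\|f_0\|.\tag{1.4}$$

*(b) Estimate (1.4) is false for every $\lambda>1$.*

*(c) For any datum $F_0$, the solution starting from $N^{-3}F_0(x,v/N)$ is relaxing for all sufficiently large $N$.*

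No derivative, moment or entropy of $F_0$ is required.

**Theorem 2 (energy growth).** *Let $\alpha>0$, and let $F$ be a relaxing solution with finite initial energy and zero total momentum. There is $\theta>0$ such that*
$$e^{-2\beta t}\iint v\otimes v\,F(t)\,dx\,dv=\theta M_*+O(e^{-\lambda t})\qquad\text{for every }\lambda<\min(1,\gamma+2\beta).$$

The next theorem uses a branching process in $\mathbb R^3$. Each particle moves by $\dot k=-A^Tk$. Independently, at rate $1$, it splits into
$$k^\pm=\tfrac12(k\pm|k|\sigma),\qquad\sigma\text{ having law }b(\sigma\cdot k/|k|)\,d\sigma.$$
Let $k_i(t)$ be the particles at time $t$ descending from one particle $k$, and set
$$\Lambda(p)=\lim_{t\to\infty}\frac1t\log\sup_{|k|=1}\mathbb E_k\sum_i|k_i(t)|^p.$$
The limit exists by submultiplicativity, and $\Lambda$ is convex by Hölder's inequality. We shall see that $\Lambda(2)=2\beta$. Call $\alpha$ **subcritical** if $\Lambda(p)<p\beta$ for some $p>2$.

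**Theorem 3 (exact range of self-similarity).** *Let $F$ and $\theta$ be as in Theorem 2.*

*(a) A profile exists if and only if $\alpha$ is subcritical.*

*(b) If $\alpha$ is subcritical, the profile $G$ is unique and has a density, and*
$$\|\widetilde F(t)-G_\theta\|\to0,\qquad G_\theta(v)=\theta^{-3/2}G(v/\sqrt\theta).$$
*Moreover $G$ is stable: for data with zero momentum, $\sup_{t\ge0}\|\widetilde F(t)-G\|\to0$ as*
$$d(F_0):=\|F_0-G\|+\iint|v|^2|F_0-G|\,dx\,dv\to0.$$

*(c) If $\alpha$ is not subcritical, then $\widetilde F(t)$ converges weakly to $dx\otimes\delta_{v=0}$, although its energy tends to $3\theta>0$.*

*(d) Every $\alpha<5\gamma/3$ is subcritical. No $\alpha\ge500/\gamma^2$ is subcritical.*

The existence range in (d) is thirty times that of [5]. The nonexistence statement shows that the expectation in [14] fails for cutoff kernels. In particular, stability at large shear cannot be formulated around a profile.

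**Theorem 4 (uniform norm).** *Let $F$ be as in Theorem 2, with $F_0$ bounded.*

*If $\alpha$ is subcritical and $3\beta<1$, which holds whenever $\alpha<5\gamma/3$, then $G$ is bounded and*
$$\|\widetilde F(t)-G_\theta\|_{L^\infty_{x,v}}\to0,\qquad\|\widetilde f(t)\|_{L^\infty_{x,v}}=O(e^{-\lambda t})\quad\text{for every }\lambda<1-3\beta.$$
*Also $\sup_t\|\widetilde F(t)-G\|_\infty\to0$ as $d(F_0)+\|F_0-G\|_\infty\to0$.*

*If $3\beta>1$, then $\|\widetilde F(t)\|_\infty\to\infty$.*

The last assertion shows that the norm of [11] cannot be kept for general $\alpha$.

**Comparison with [11].** Our constants are not uniform as $\alpha\to0$, and we do not reprove the weighted bounds of [11]. Our conclusions do apply to the solutions constructed there. Those satisfy $\|f(t)\|\to0$ and $\|\widetilde F(t)-G\|\le C\varepsilon_0$, where $\varepsilon_0$ bounds the initial perturbation. If $C\varepsilon_0<\frac12$, then $\bar F(t)\in\mathcal C_{1/2}$ for large $t$, so Theorem 1 applies from a late time. By Theorem 4 and interpolation, these solutions converge to $G_\theta$ in every weighted $L^\infty$ norm with a smaller polynomial weight.

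We leave open the endpoint $\lambda=1$, and whether the subcritical set is an interval.

**Method and credits.** Shear spreads the velocities to infinity (Section 3). Transport then mixes space so quickly that only the loss term matters for $f$ (Sections 4 and 5). No coercivity of a linearized collision operator is used.

Comparison with homogeneous solutions goes back to Arkeryd, Esposito and Pulvirenti [2]. Section 3 adapts a unitary-representation argument of Furstenberg [12]. Smoothing by an iterated gain term appears in Abrahamsson [1]. We use Bobylev's Fourier identity, the Wild–McKean tree expansion, and the $|k|^p$ contraction of [6, 7]. Subcriticality is an anisotropic form of the Kahane–Peyrière–Biggins condition [4, 15], whose role in one-dimensional kinetic models is studied in [3, 8].

## 2. Preliminaries

### Local theory

Let $\tau=t-s$. The transport propagator $S(t,s)$ is the push-forward by
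$$(x,v)\mapsto(x+Dv,\ e^{-\tau A}v),\qquad D=\int_s^te^{-\eta rA}e^{-(r-s)A}dr=\tau(I-c_{t,s}A),$$
where $c_{t,s}$ is a scalar. It is a strongly continuous family of positive isometries of $X$. On functions of $v$ alone it acts by $U_\tau h(v)=h(e^{\tau A}v)$.

We have $\|Q^+(g,h)\|\le\|g\|\|h\|$ and $\|Q(g,h)\|\le2\|g\|\|h\|$. Picard iteration therefore gives local existence, uniqueness, continuous dependence, and continuation as long as $\|F\|$ is bounded. Adding a large multiple of $F$ to both sides of (1.1) makes the iteration preserve positivity. Mass is conserved, so homogeneous solutions are global.

The inequality $|v'|^2\le|v|^2+|v_*|^2$ gives
$$\iint|v|^2|Q(g,g)|\,dx\,dv\le3\|g\|\iint|v|^2|g|\,dx\,dv.\tag{2.1}$$
Hence finite energy persists. Zero total momentum also persists, since momentum evolves by $e^{-tA}$.

For a probability density $H(v)$ put
$$K_Hg=2Q^+(H,g)-\rho_gH,\qquad\|K_H\|_{X\to X}\le3.$$
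Write $K_t=K_{\bar F(t)}$ and $\mathsf n=Q(f,f)-\overline{Q(f,f)}$, so that $\|\mathsf n\|\le4\|f\|^2$. Then
$$\bar F(t)=e^{-(t-s)}U_{t-s}\bar F(s)+\int_s^te^{-(t-r)}U_{t-r}\big[Q^+(\bar F,\bar F)+\overline{Q(f,f)}\big](r)\,dr,\tag{2.2}$$
$$f(t)=e^{-(t-s)}S(t,s)f(s)+\int_s^te^{-(t-r)}S(t,r)\big[K_rf(r)+\mathsf n(r)\big]dr.\tag{2.3}$$
If $H$ is the homogeneous solution with $H(s)=\bar F(s)$, Gronwall's lemma gives
$$\|\bar F(t)-H(t)\|_1\le e^{4(t-s)}\sup_{[s,t]}\|f\|^2.\tag{2.4}$$

### Fourier representation

Let $\langle\cdot\rangle$ denote the average over $\sigma$ in a splitting, and let $k(s)=e^{-sA^Tk\,}\!$ stand for the free motion, that is, $k(s)=\exp(-sA^T)k$. Bobylev's identity is $\widehat{Q^+(g,h)}(k)=\langle\hat g(k^+)\hat h(k^-)\rangle$. Thus the Fourier transform of a homogeneous solution satisfies
$$\psi(t,k)=e^{-t}\psi(0,k(t))+\int_0^te^{-s}\big\langle\psi(t-s,k(s)^+)\,\psi(t-s,k(s)^-)\big\rangle ds.\tag{2.5}$$
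Solutions with $|\psi|\le1$ are unique by Gronwall's lemma. Conditioning on the first splitting shows that they are given by
$$\psi(t,k)=\mathbb E_k\prod_i\psi(0,k_i(t)).\tag{2.6}$$
The vectors $k^\pm$ are orthogonal, almost surely nonzero, and sum to $k$. Since $2|k\cdot A^Tk|\le\alpha|k|^2$,
$$Z_t:=\sum_i|k_i(t)|^2\le e^{\alpha t}|k|^2.\tag{2.7}$$

## 3. Shear spreads the velocities

Energy growth alone does not show that most particles become fast. We need a negative moment of $Z_t$.

**Lemma 5.** $\sup_{|k|=1}\mathbb E_kZ_t^{-3/4}\to0$ *as* $t\to\infty$.

*Proof.* Let $\pi_i$ be the product of the ratios $|k^\pm|^2/|k|^2$ at the splittings along the ancestry of particle $i$. Then $\sum_i\pi_i=1$. Follow one line of descent, choosing each child with probability equal to its ratio, and put $\xi_t=k_i(t)/\sqrt{\pi_i}$ along this line. Jensen's inequality gives
$$\mathbb E_kZ_t^{-3/4}\le\mathbb E_k\sum_i\pi_i\big|k_i(t)/\sqrt{\pi_i}\big|^{-3/2}=\mathbb E_k|\xi_t|^{-3/2}.$$

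Between jumps, $\dot\xi=-A^T\xi$. Jumps occur at rate $1$, preserve $|\xi|$, and change its direction by the Markov operator
$$J\phi(n)=\int_{S^2}8(n\cdot\omega)_+^3\,b\big(2(n\cdot\omega)^2-1\big)\phi(\omega)\,d\omega.$$
To obtain this formula, use that $b$ is even and substitute $\sigma=2(n\cdot\omega)\omega-n$.

The kernel of $J$ is bounded and symmetric. So $J$ is compact and self-adjoint on $L^2(S^2)$, and maps $L^2$ to $L^\infty$. By the Funk–Hecke formula, its eigenvalue on harmonics of degree $l\ge1$ is an average of the Legendre polynomial $P_l$ against a probability density. These eigenvalues are less than $1$ and tend to $0$. Therefore
$$((1-J)\phi,\phi)_{L^2}\ge c\operatorname{dist}(\phi,\text{constants})^2.\tag{3.1}$$

Let $g_t=e^{-tA^T}$ and
$$V_t\phi(n)=|g_tn|^{-3/2}\phi(g_tn/|g_tn|).$$
This is a unitary group on $L^2(S^2)$, because $n\mapsto g_tn/|g_tn|$ has Jacobian $|g_tn|^{-3}$. The function $\phi_t(n)=\mathbb E_n|\xi_t|^{-3/2}$ satisfies
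$$\phi_t=e^{-t}V_t1+\int_0^te^{-s}V_sJ\phi_{t-s}\,ds.\tag{3.2}$$
Thus $\phi_t=\Sigma_t1$, where $\Sigma_t$ is the semigroup obtained by adding $J-1$ to the generator of $V_t$. It obeys
$$\|\Sigma_1\phi\|_2^2+2\int_0^1((1-J)\Sigma_t\phi,\Sigma_t\phi)\,dt=\|\phi\|_2^2.$$

Suppose $\|\Sigma_1\|=1$. By (3.1), there are unit vectors $\phi^j$ with
$$\int_0^1\operatorname{dist}(\Sigma_t\phi^j,\text{constants})^2dt\to0.$$
Duhamel's formula then gives $\sup_{t\le1}\|\Sigma_t\phi^j-V_t\phi^j\|_2\to0$. Along a subsequence, $V_t\phi^j$ approaches the constants for almost every $t\in[0,1]$. Choose two such times $t<t'$. A further subsequence of $V_t\phi^j$ converges to a nonzero constant, which $V_{t'-t}$ must map to a constant. This is impossible, since $|g_{t'-t}n|$ is not constant on $S^2$.

Hence $\|\phi_t\|_2\le Ce^{-ct}$. Insert this into (3.2), and use $J:L^2\to L^\infty$ together with $\|V_s\|_{L^\infty\to L^\infty}\le(1+\alpha s)^{3/2}$. We obtain $\|\phi_t\|_\infty\to0$. ∎

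With $\mu$ the standard Gaussian density, define the concentration of a probability measure $H$ at scale $\ell$ by
$$\mathsf c_\ell(H)=\iint e^{-|v-v_*|^2/(2\ell^2)}\,dH(v)\,dH(v_*)=\int|\widehat H(k/\ell)|^2\mu(k)\,dk.$$

**Proposition 6.** *Fix $\kappa$ and $r,\ell>0$. Uniformly over homogeneous solutions with $H(0)\in\mathcal C_\kappa$,*
$$\sup_{|k|\ge r}|\widehat H(t,k)|\to0\quad\text{and}\quad\mathsf c_\ell(H(t))\to0\qquad(t\to\infty).$$

*Proof.* The inequality $1-\cos2x\le4(1-\cos x)$ gives $1-|\widehat H(0,2k)|^2\le4(1-|\widehat H(0,k)|^2)$. Iterating it,
$$|\widehat H(0,k)|\le\psi_0(k):=\exp\big(-\tfrac\kappa8\min(|k|^2,1)\big).$$
By (2.6), $|\widehat H|\le\psi$, where $\psi$ solves (2.5) with initial value $\psi_0$. Let
$$m=\sup_{r>0}\ \limsup_{t\to\infty}\ \sup_{|k|\ge r}\psi(t,k).$$
We have $\sum_i\min(|k_i|^2,1)\ge\min(Z_t,1)$. Lemma 5 and scaling give $\sup_{|k|\ge r}\mathbb P_k(Z_t\le1)\to0$. So $m\le e^{-\kappa/8}<1$.

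Now fix $r,\epsilon>0$ and let $|k|\ge r$ in (2.5). Outside a set of $(s,\sigma)$ of probability at most $\epsilon$, we have $s\le T$ and $|k(s)^\pm|\ge r'$, where $T$ and $r'>0$ depend only on $r$ and $\epsilon$. It follows that $m\le\epsilon+m^2$. Hence $m\le m^2$, and $m=0$. The statement about $\mathsf c_\ell$ follows from its Fourier formula. ∎

## 4. Smoothing and phase mixing

Let $\mathcal T_zg(v)=g(v-z)$, and let $\|\cdot\|_1$ also denote total variation.

**Lemma 7.** *For each $T>0$ there is a nondecreasing function $\varpi_T$ with $\varpi_T(0+)=0$ such that the following holds. For $0\le\tau\le T$, $v\ne v_*$ and $y\in\mathbb R^3$, the measure $m=Q^+(U_\tau Q^+(\delta_v,\delta_{v_*}),\delta_y)$ satisfies*
$$\|\mathcal T_zm-m\|_1\le\varpi_T\big(|z|/|v-v_*|\big).$$

*Proof.* By dilation assume $|v-v_*|=2$. Put $E=e^{-\tau A}$. Up to translation, $m$ is the image of $b(e\cdot\sigma)b(n\cdot\sigma')\,d\sigma\,d\sigma'$ under
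$$\Psi(\sigma,\sigma')=\tfrac12(w+|w|\sigma'),\qquad w=w_0+E\sigma,\quad n=w/|w|,$$
for some $e\in S^2$ and $w_0\in\mathbb R^3$.

Let $\Pi_\sigma$ be the orthogonal projection onto $\sigma^\perp$, and let $p=\Pi_\sigma E^T(n+\sigma')$. Where $w\neq0$ and $p\ne0$, define a tangent field $Y=(\xi,\xi')$ on $S^2\times S^2$ by
$$\xi=\frac{2(z\cdot\sigma')p}{|p|^2},\qquad\xi'=\frac{\Pi_{\sigma'}(2z-E\xi)}{|w|}.$$
Comparing the components along $\sigma'$ and orthogonal to it gives
$$2\,d\Psi(Y)=E\xi+(n\cdot E\xi)\sigma'+|w|\xi'=2z.$$

Take uniformly bounded smooth functions $b_\epsilon\to b$ in $L^1(-1,1)$. Take a smooth cutoff $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Replace the density on $S^2\times S^2$ by
$$D_\epsilon=b_\epsilon(e\cdot\sigma)\,b_\epsilon(n\cdot\sigma')\,\chi(|w|/\epsilon)\,\chi(|p|/\epsilon).$$
The $L^1$ error tends to $0$ as $\epsilon\to0$, uniformly in $w_0,e,\tau$. Indeed, $|w|\le2\epsilon$ confines $\sigma$ to a ball of radius $C_T\epsilon$. For fixed $\sigma$, the condition $|p|\le2\epsilon$ confines $\sigma'$ to the $C_T\epsilon$-neighbourhood of a line. Each of these sets meets $S^2$ in area $O_T(\epsilon)$.

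The field $D_\epsilon Y$ has $C^1$ norm at most $C_{\epsilon,T}|z|$. This is uniform in $w_0$, because $w$ enters only through $w/|w|$, $1/|w|$ and $\chi(|w|/\epsilon)$. For $\phi\in C_c^1(\mathbb R^3)$, integration by parts on $S^2\times S^2$ gives
$$\Big|\int(z\cdot\nabla\phi)(\Psi)\,D_\epsilon\Big|=\Big|\int\phi(\Psi)\operatorname{div}(D_\epsilon Y)\Big|\le C_{\epsilon,T}|z|\|\phi\|_\infty.$$
Therefore $\|\mathcal T_zm-m\|_1\le o_{\epsilon\to0}(1)+C_{\epsilon,T}|z|$. Take the infimum over $\epsilon$. ∎

Define seminorms
$$\Omega^0_R(H)=\sup_{|z|\le R}\|(\mathcal T_z-1)H\|_1,\qquad\Omega^1_R(H)=\sup_y\Omega_R^0\big(Q^+(H,\delta_y)\big),$$
each bounded by $2\|H\|_1$. Let $\Omega_R=\Omega^0_R+\Omega^1_R$.

**Lemma 8.** *For each $\delta>0$ there are $T_1$ and $L$ such that, for every solution on $[t-T_1,t]$ and every $R>0$,*
$$\Omega_R(\bar F(t))\le\delta+12\sup_{t-T_1\le s\le t}\Big(\mathsf c_{LR}(\bar F(s))+\|f(s)\|^2\Big).$$

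*Proof.* Let $T_1=2T$, $R'=(1+\alpha T)R$ and $\varpi=\varpi_T((1+\alpha T)/L)$. Let $B$ be the supremum in the statement.

For a probability density $H$, the set $\{|v-v_*|\le LR\}$ has $H\otimes H$-measure at most $2\mathsf c_{LR}(H)$. So for $\tau\le T$, Lemma 7 gives
$$\Omega^1_{R'}\big(U_\tau Q^+(H,H)\big)\le\varpi+4\mathsf c_{LR}(H).$$
Applying (2.2) over an interval of length $T$, we get
$$\Omega^1_{R'}(\bar F(s))\le2e^{-T}+\varpi+4B\qquad(t-T\le s\le t).$$
Next, $\Omega^0_R(U_\tau Q^+(H,H))\le\Omega^1_{R'}(H)$ for $\tau\le T$. A second application of (2.2) gives $\Omega^0_R(\bar F(t))\le4e^{-T}+\varpi+8B$. Add the two bounds. Then choose $T$, and afterwards $L$, so that $6e^{-T}+2\varpi\le\delta$. ∎

**Lemma 9 (mixing).** *Let $H,H'$ be probability densities, $t>s$, and $R\ge\alpha+1/(t-s)$. If $g\in X$ and $\bar g=0$, then*
$$\|K_{H'}S(t,s)K_Hg\|\le6\big(\Omega_R(H)+\Omega_R(H')\big)\|g\|.$$

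*Proof.* A bounded operator on $L^1_v$ acts on $X$ with the same norm, as one checks on simple functions. Translation covariance of $Q^+$ gives
$$K_H(\mathcal T_z-1)g=2\mathcal T_zQ^+\big((\mathcal T_{-z}-1)H,g\big)+2(\mathcal T_z-1)Q^+(H,g).$$
This identity and the definition of $K_H$ show that, for $|z|\le R$,
$$\|K_H(\mathcal T_z-1)\|\le2\Omega_R(H),\qquad\|(\mathcal T_z-1)K_H\|\le2\Omega_R(H).\tag{4.1}$$

Let $S=S(t,s)$ and $\tau=t-s$. Let $\Theta_y$ be translation in $x$ by $y\in\mathbb T^3$. The matrix $D$ of Section 2 is triangular with diagonal entries $\tau$. So we can solve $Dz=y\pmod{\mathbb Z^3}$ with $|z_j|\le1/(2\tau)$, choosing $z_2,z_3$ first and then $z_1$. Put $z'=e^{-\tau A}z$. Then $|z|,|z'|\le R$, and the formula for the flow gives
$$\Theta_yS=\mathcal T_{-z'}S\mathcal T_z.$$
Since $\Theta_y$ commutes with $S$ and $K_H$,
$$K_{H'}SK_H(\Theta_y-1)=K_{H'}(\mathcal T_{-z'}-1)S\mathcal T_zK_H+K_{H'}S(\mathcal T_z-1)K_H.$$
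By (4.1), this operator has norm at most $6(\Omega_R(H)+\Omega_R(H'))$. Apply it to $g$ and average over $y$, using $\int\Theta_yg\,dy=0$. ∎

## 5. Proof of Theorem 1

### Part (a)

Fix $\lambda\in(0,1)$, and put $\delta=(1-\lambda)^2/100$ and $R=\alpha+1/\delta$. Take $T_1,L$ from Lemma 8, applied with $\delta/3$. By Proposition 6, choose $T$ so that every homogeneous solution starting in $\mathcal C_\kappa$ satisfies
$$\sup_{|k|\ge1}|\widehat H(t,k)|\le\tfrac14,\qquad\mathsf c_{LR}(H(t))\le\tfrac\delta{36}\qquad(t\ge T).$$
Choose $\varepsilon_1\in(0,\delta]$ with $e^{8T}\varepsilon_1^2\le\delta/108$. Suppose that $\|f\|\le\varepsilon_1$ on $[0,t_*]$.

**The mean stays spread.** By (2.4) and induction, $\bar F(jT)\in\mathcal C_\kappa$ whenever $jT\le t_*$. For $t\in[T,t_*]$, compare $\bar F(t)$ with the homogeneous solution started at a time $jT\in(t-2T,t-T]$. The functional $\mathsf c_\ell$ is $2$-Lipschitz in $L^1$ on probability densities, so
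$$\mathsf c_{LR}(\bar F(t))+\|f(t)\|^2\le\delta/18.$$
Lemma 8 now gives $\Omega_R(\bar F(t))\le\delta$ for $T_0:=T+T_1\le t\le t_*$.

**The fluctuation decays.** By (2.3), $\|f(t)\|\le e^{3t}\|f_0\|$ on $[0,t_*]$. If $t_*>T_0$, Lemma 9 and the bound $\|K_t\|\le3$ give
$$\|K_tS(t,s)K_sf(s)\|\le\big(12\delta+9\cdot\mathbf 1_{\{t-s\le\delta\}}\big)\|f(s)\|\qquad(T_0\le s\le t\le t_*).$$
Let $Y=\sup_{T_0\le t\le t_*}e^{\lambda(t-T_0)}\|f(t)\|$. Applying $K_t$ to (2.3) with $s=T_0$ yields
$$e^{\lambda(t-T_0)}\|K_tf(t)\|\le3\|f(T_0)\|+\Big(9\delta+\frac{12\delta+12\varepsilon_1}{1-\lambda}\Big)Y.$$
Substituting this back into (2.3) gives
$$Y\le\frac4{1-\lambda}\|f(T_0)\|+\frac{37\delta}{(1-\lambda)^2}Y.$$
The last coefficient is less than $\frac12$. Hence, on $[0,t_*]$,
$$\|f(t)\|\le C_1e^{-\lambda t}\|f_0\|,\qquad C_1=\frac{8e^{4T_0}}{1-\lambda}.$$
If $\|f_0\|\le\varepsilon_\lambda:=\varepsilon_1/(2C_1)$, a continuity argument keeps $\|f\|\le\varepsilon_1$ throughout the existence interval. The solution is then global, since $\|F\|\le1+\|f\|$.

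All these estimates are independent of the initial time, also when $\eta=1$. Set $\varepsilon(\alpha,\kappa)=\varepsilon_{1/2}$. For another value of $\lambda$, restart at one of the times $jT$ from the argument for $\lambda=\frac12$, late enough that $\|f(jT)\|\le\varepsilon_\lambda$. This time depends only on $\alpha,\kappa,\lambda$, and (1.4) follows.

### Parts (b) and (c)

Let $F_0$ be any datum. Let $F_N$ solve (1.1) with datum $F_0$ and with the spatial transport multiplied by $N$. Let $S_N$ be the corresponding propagator. Let $H$ be the homogeneous solution starting from $\bar F_0$, and put $g_N(t)=e^{-t}S_N(t,0)f_0$.

We claim that, for every $T$, the solution $F_N$ exists on $[0,T]$ for large $N$, and
$$\sup_{t\le T}\|F_N(t)-H(t)-g_N(t)\|\to0\qquad(N\to\infty).\tag{5.1}$$
The approximate solution $H+g_N$ has residual
$$\mathsf r_N=2Q^+(H,g_N)+Q^+(g_N,g_N)-\rho_{g_N}(H+g_N),$$
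which is uniformly bounded in $X$. By dominated convergence and Gronwall's lemma, it suffices to show that $\|\mathsf r_N(t)\|\to0$ for each $t>0$.

By density we may assume that $f_0$ is a mean-zero trigonometric polynomial in $x$ with coefficients in $L^1_v$. Since $D$ is invertible, $g_N(t)$ is then a finite sum of terms $e^{2\pi in\cdot x}e^{-iN\xi\cdot v}h(v)$, with $\xi\ne0$ and $h\in L^1$ independent of $N$. The Riemann–Lebesgue lemma gives $\rho_{g_N}\to0$ uniformly in $x$. It remains to show that
$$Q^+\big(e^{-iN\xi\cdot v}h,\ e^{-iN\xi'\cdot v}h'\big)\to0\quad\text{in }L^1\qquad\text{if }(\xi,\xi')\ne(0,0).$$
Write the gain term in the $\omega$-representation, where $v'=v+((v_*-v)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The phase $\xi\cdot v'+\xi'\cdot v_*'$ is affine in $v_*$. Its gradient $\xi'+((\xi-\xi')\cdot\omega)\omega$ is nonzero for almost every $\omega$. Apply the Riemann–Lebesgue lemma in $v_*$, and then dominated convergence in $(v,\omega)$. This proves (5.1). In particular,
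$$\|F_N(t)-\bar F_N(t)\|\to e^{-t}\|f_0\|.$$

For (b), take $F_0$ as in (a) with $f_0\ne0$. For integer $N$, the function $F_N(t,Nx,v)$ solves (1.1). Its datum has the same mean and the same fluctuation norm as $F_0$. So (1.4) implies $e^{-t}\le Ce^{-\lambda t}$ for all $t$, which forces $\lambda\le1$.

For (c), the solution in question is $F=N^{-3}F_N(t,x,v/N)$. Choose $T$ with $e^{-T}\|f_0\|<\varepsilon(\alpha,\frac12)$. By (5.1), the Fourier transform of $\bar F(T)$ is $\widehat H(T,Nk)+o(1)$, uniformly in $k$. So $\bar F(T)\in\mathcal C_{1/2}$ for large $N$, and part (a) applies from time $T$. ∎

## 6. Proof of Theorem 2

For a symmetric matrix write $M^\circ=M-\frac13(\operatorname{tr}M)I$. By axial symmetry and the definition of $\gamma$,
$$\tfrac12\int b(\sigma\cdot u/|u|)\big(|u|^2\sigma\otimes\sigma-u\otimes u\big)d\sigma=-\gamma(u\otimes u)^\circ.\tag{6.1}$$
Let $M(t)=\iint v\otimes v\,F$. Using (6.1) with $u=v-v_*$, zero momentum, and (2.1), we get
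$$\dot M=\mathcal MM+\mathcal R,\qquad\mathcal MM=-AM-MA^T-\gamma M^\circ,\qquad|\mathcal R|\le C\|f\|\operatorname{tr}M,\tag{6.2}$$
where $\mathcal R=\iint v\otimes v\,Q(f,f)$.

Substituting (1.2) shows that $\mathcal MM_*=2\beta M_*$. The map $\mathcal DM=-AM-MA^T$ satisfies $\mathcal D^3=0$, $\operatorname{tr}\mathcal DI=0$ and $\operatorname{tr}\mathcal D^2I=2\alpha^2$. Since $\mathcal M+\gamma$ is a rank-one perturbation of $\mathcal D$,
$$\det(s-\gamma-\mathcal M)=s^6\Big(1-\frac\gamma3\operatorname{tr}\big[(s-\mathcal D)^{-1}I\big]\Big)=s^3\Big(s^3-\gamma s^2-\frac23\gamma\alpha^2\Big).$$
The cubic has exactly one real root, $\gamma+2\beta$, and its other roots have real part $-\beta$. Thus $2\beta$ is a simple eigenvalue of $\mathcal M$, and all other eigenvalues have real part at most $-\gamma$.

The adjoint of $\mathcal M$ is obtained by exchanging the indices $1$ and $2$. So it has a positive definite eigenvector $M^*$ with eigenvalue $2\beta$. Put $\mathcal E(M)=\operatorname{tr}(M^*M)/\operatorname{tr}(M^*M_*)$, which is comparable to $\operatorname{tr}M$ for $M\ge0$. Applying $\mathcal E$ to the second moments of (1.3) shows that the exponent there must be $\beta$.

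For $\widetilde M=e^{-2\beta t}M$, equation (6.2) gives
$$\Big|\frac d{dt}\log\mathcal E(\widetilde M)\Big|\le C\|f(t)\|.\tag{6.3}$$
Hence $\widetilde M$ is bounded, and $\mathcal E(\widetilde M)=\theta+O(e^{-\lambda t})$ for some $\theta>0$ and every $\lambda<1$. The remainder $\widetilde M-\mathcal E(\widetilde M)M_*$ solves a linear system with spectrum in $\{\operatorname{Re}\le-\gamma-2\beta\}$ and forcing $O(\|f\|)$. Duhamel's formula completes the proof. ∎

## 7. Proof of Theorem 3

Put $\tilde k_i=e^{-\beta t}k_i(t)$ and $q(k)=\frac12k\cdot M_*k$. Define
$$\mathcal N_t\psi(k)=\mathbb E_k\prod_i\psi(\tilde k_i),\qquad P_tu(k)=\mathbb E_k\sum_iu(\tilde k_i).$$
Both are semigroups, and both commute with dilations. By (2.6), $\mathcal N_t$ is the rescaled homogeneous flow in Fourier variables. In particular, for a probability measure of finite energy, (1.3) is equivalent to $\mathcal N_t\widehat G=\widehat G$ for all $t$. For functions bounded by $1$,
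$$|\mathcal N_t\psi-\mathcal N_t\psi'|\le P_t|\psi-\psi'|.\tag{7.1}$$
The generator of $P_t$ is
$$\mathcal Lu=-(\beta k+A^Tk)\cdot\nabla u+\langle u(k^+)+u(k^-)-u(k)\rangle.$$
By (6.1), it acts on quadratic forms as $\mathcal M-2\beta$. Thus $P_tq=q$ and $\Lambda(2)=2\beta$.

Let $\varphi(t)$ be the Fourier transform of $\int\widetilde F(t)\,dx$. It solves the rescaled form of (2.5) with an additional source $\mathsf s$ coming from $\overline{Q(f,f)}$. This term has zero mass and momentum, so (2.1) gives $|\mathsf s(t,k)|\le Cq(k)\|f(t)\|\operatorname{tr}\widetilde M(t)$.

Subtract the equation for $\mathcal N_{t-s}\varphi(s)$, and use $|z_1z_2-z_1'z_2'|\le|z_1-z_1'|+|z_2-z_2'|$ on the unit disc. Iterating the resulting linear Volterra inequality gives
$$|\varphi(t)-\mathcal N_{t-s}\varphi(s)|\le\int_s^tP_{t-r}|\mathsf s(r)|\,dr\le Cq\int_s^t\|f(r)\|\operatorname{tr}\widetilde M(r)\,dr.\tag{7.2}$$

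### Step 1. A candidate profile

The process $W_t=\sum_iq(\tilde k_i)$ is a nonnegative martingale with mean $q(k)$. Let $W_\infty$ be its limit, and set
$$\Phi(k)=\lim_{t\to\infty}\mathcal N_te^{-q}(k)=\mathbb E_ke^{-W_\infty}.$$
Then $0\le1-\Phi\le q$. By Lévy's continuity theorem and Fatou's lemma, $\Phi$ is the characteristic function of a symmetric probability measure of finite energy.

Dominated convergence gives $\mathcal N_t\Phi=\Phi$. Expanding this identity at $k=0$, with (2.7) providing domination, shows that the quadratic part of $\Phi$ is fixed by $P_t$. Since the eigenvalue $2\beta$ is simple,
$$1-\Phi=\theta_0q+o(|k|^2)\qquad\text{for some }\theta_0\in[0,1].$$
Also, $\Phi(sk)=\mathbb E_ke^{-s^2W_\infty}$ is nonincreasing in $s>0$. So if $\theta_0>0$, then $\Phi<1$ away from the origin.

### Step 2. Subcriticality implies $\theta_0=1$

By convexity of $\Lambda$, there is $p\in(2,4]$ with
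$$P_t|k|^p\le Ce^{-ct}|k|^p.\tag{7.3}$$
Since $W_1\le C|k|^2$ and $\mathbb E_kW_1=q(k)$, Taylor's formula gives
$$|\mathcal N_1e^{-q}-e^{-q}|\le C\min(|k|^4,1)\le C|k|^p.$$
By (7.1) and (7.3), $|\mathcal N_{j+1}e^{-q}-\mathcal N_je^{-q}|\le Ce^{-cj}|k|^p$. Summing over $j$ gives $|\Phi-e^{-q}|\le C|k|^p$. Hence $\theta_0=1$, and $\Phi=\widehat G$ for a profile $G$.

### Step 3. $\theta_0>0$ implies subcriticality

We construct a strict supersolution that is homogeneous of degree greater than $2$.

Let $u=1-\Phi$, and let $y=\theta_0-u/q$ on $\mathbb R^3\setminus\{0\}$. The function $y$ is continuous and tends to $0$ at the origin. It is positive, because $1-\cos x<x^2/2$ for $x\ne0$.

Put $\tau=1/\alpha$. From $\mathcal N_\tau\Phi=\Phi$ we get
$$P_\tau u-u=\mathbb E_k\Big[\sum_iu(\tilde k_i)-1+\prod_i\big(1-u(\tilde k_i)\big)\Big].$$
The integrand is nonnegative. When there are exactly two particles, it equals $u(\tilde k_1)u(\tilde k_2)$. With probability bounded below, there are exactly two particles and both have length comparable to $|k|$. Hence
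$$P_\tau u-u\ \text{ has a positive lower bound on every compact subset of }\mathbb R^3\setminus\{0\}.\tag{7.4}$$

Let $4\delta=\min_{1/2\le|k|\le1}y(k)$. Choose $r\in(0,\frac12)$ with $y\le\delta$ on $\{|k|=r\}$, and define $\epsilon>0$ by $r^{-\epsilon}=2$. Set
$$h(k)=q(k)\inf_{0<s\le1/|k|}s^{-\epsilon}\big(y(sk)+\delta\big).$$
This function is homogeneous of degree $2+\epsilon$. Fix $|k|=1$. The expression being minimized is:

- at least $\delta$ for all $s\le1$;
- at most $4\delta$ at $s=r$;
- at least $5\delta$ for $s\in[\frac12,1]$;
- greater than $4\delta$ for $s<r^2$.

So $\delta q(k)\le h(k)\le4\delta q(k)$, and the infimum is attained at some $s_*\in[r^2,\frac12]$.

Let $V=(\theta_0+\delta)q-u$. For $0<|k'|\le2$, the value $s_*$ is admissible in the infimum defining $h(k')$. Thus $h(k')\le s_*^{-2-\epsilon}V(s_*k')$, with equality at $k'=k$. By (2.7), all particles at time $\tau$ satisfy $|\tilde k_i|\le e^{1/2}<2$. Using $P_\tau q=q$ and (7.4), we obtain
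$$P_\tau h(k)\le s_*^{-2-\epsilon}(P_\tau V)(s_*k)\le h(k)-c,$$
with $c>0$ independent of $k\in S^2$. By homogeneity, $P_\tau h\le(1-c')h$ for some $c'>0$. Since $h$ is comparable to $|k|^{2+\epsilon}$, iteration gives $\Lambda(2+\epsilon)<(2+\epsilon)\beta$.

### Step 4. Proof of (a) and (c)

Suppose $\alpha$ is not subcritical. By Step 3, $\theta_0=0$. So $\Phi\equiv1$, and $W_\infty=0$ almost surely.

Any centered probability measure $H$ of finite energy satisfies $|1-\widehat H|\le Cq$. Therefore
$$|1-\mathcal N_t\widehat H(k)|\le\mathbb E_k\min(2,CW_t)\to0.$$
Thus no profile exists. Together with Step 2, this proves (a).

Letting $t\to\infty$ and then $s\to\infty$ in (7.2) gives $\varphi(t,k)\to1$. Since $\|f(t)\|\to0$, this proves (c).

### Step 5. Proof of (b)

Let $\alpha$ be subcritical, and take $p$ as in (7.3).

**Weak convergence and uniqueness.** For all $s\ge0$ and $\epsilon>0$, expansion at $k=0$ gives
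$$|\varphi(s)-\widehat{G_\theta}|\le\big(C|\widetilde M(s)-\theta M_*|+\epsilon\big)q+C_{s,\epsilon}|k|^p.$$
Apply (7.1), (7.2) and (7.3). Let $t\to\infty$, then $\epsilon\to0$, then $s\to\infty$, using Theorem 2. We find that $\varphi(t)\to\widehat{G_\theta}$ locally uniformly.

Any profile $G'$ has second-moment matrix $M_*$. So $|\widehat{G'}-\Phi|\le\epsilon q+C_\epsilon|k|^p$ for every $\epsilon>0$. Applying (7.1) and (7.3) gives $G'=G$.

**Nonconcentration.** Let $m=\sup_{k\ne0}\lim_{s\to\infty}\Phi(sk)$. By Step 1, $m\le\max_{|k|=1}\Phi<1$. Apply (2.5) to the solution $\Phi(e^{\beta t}k)$, and let $k\to\infty$ along a ray. This gives $m\le e^{-t}m+(1-e^{-t})m^2$, so $m=0$. By dominated convergence,
$$\mathsf c_\ell(G_\theta)\to0\qquad(\ell\to0).\tag{7.5}$$

**Claim.** *Let $F^j$ be global solutions and let $t_j\to\infty$. Suppose that, locally uniformly in $k$,*
$$\sup_{s\ge t_j/2}\big(\|f^j(s)\|+|\varphi^j(s,k)-\widehat{G_\theta}(k)|\big)\to0.$$
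*Then $H_j=\int\widetilde{F^j}(t_j)\,dx$ converges to $G_\theta$ in total variation.*

To prove this, apply Lemma 8 with $R=re^{\beta t_j}$ and rescale. With $L'=Le^{\beta T_1}$,
$$\limsup_j\Omega_r^0(H_j)\le\delta+12\,\mathsf c_{L'r}(G_\theta).$$
By (7.5), and since $\delta$ is arbitrary, the left side tends to $0$ as $r\to0$.

Let $\zeta_r$ be a mollifier supported in the ball of radius $r$. Then $\|H_j-\zeta_r*H_j\|_1\le\Omega^0_r(H_j)$. Weak convergence and Scheffé's lemma give $\zeta_r*H_j\to\zeta_r*G_\theta$ in $L^1$. So $(H_j)$ is Cauchy in $L^1$, which proves the claim.

**Strong convergence.** Taking $F^j=F$ in the claim shows that $G$ has a density and that $\|\widetilde F(t)-G_\theta\|\to0$.

**Stability.** If $d(F_0)$ is small, Theorem 1 applies with a fixed $\kappa$, and (6.3) bounds $\widetilde M$ uniformly. Since $\bar F_0$ and $G$ have the same mass and momentum, $|\varphi(0)-\Phi|\le C\,d(F_0)\,q$. By (1.4), (7.1) and (7.2),
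$$\sup_t\|f(t)\|\le C\,d(F_0),\qquad\sup_t|\varphi(t,k)-\Phi(k)|\le C\,d(F_0)\,|k|^2.$$
Now let $d(F_0^j)\to0$, and let $t_j\ge0$ be arbitrary. We need $\|\widetilde{F^j}(t_j)-G\|\to0$. Along subsequences with $t_j\to\infty$, this follows from the claim with $\theta=1$. Along bounded subsequences, it follows from continuous dependence. This proves (b).

### Step 6. Proof of (d)

**Moderate shear.** Write $q^\pm=q(k^\pm)$. Using $\mathcal Lq=0$ to eliminate the drift, we find
$$\mathcal L(q^2)=\big\langle(q-q^+-q^-)^2-2q^+q^-\big\rangle.$$
Wielandt's inequality [13, §7.4] states that if $M$ is positive definite with extreme eigenvalues $m_\pm$, and $x\perp x'$, then
$$(x\cdot Mx')^2\le\Big(\frac{m_+-m_-}{m_++m_-}\Big)^2(x\cdot Mx)(x'\cdot Mx').$$
The extreme eigenvalues of $M_*$ are those of its upper $2\times2$ block. Without the scalar factor, that block has trace $2+2a^2$ and determinant $1+a^2$. So the constant in Wielandt's inequality is $a^2/(1+a^2)$.

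Since $q-q^+-q^-=k^+\cdot M_*k^-$, we obtain
$$\mathcal L(q^2)\le-2\,\frac{1-a^2}{1+a^2}\,\langle q^+q^-\rangle.$$
Moreover $\langle q^+q^-\rangle\ge cq^2$. Thus $a<1$ implies $P_t(q^2)\le e^{-c't}q^2$, and so $\Lambda(4)<4\beta$. By (1.2), $a<1$ means $\alpha<5\gamma/3$.

**Large shear.** Suppose a profile $G$ exists, and put $m_1=\int|v|G>0$ and $m_2=\int|v_2|G$. Since $|v'|+|v_*'|\le\sqrt2(|v|+|v_*|)$, we have $\int|v|\,Q^+(G,G)\le\sqrt2\,m_1$.

Test (1.3) against $|v_2|$ and $|v|$. Smoothing and truncation justify this, because $G$ has a density and finite energy. We get
$$(1+\beta)m_2\le\sqrt2\,m_1,\qquad(1+\beta)m_1\le\alpha m_2+\sqrt2\,m_1.$$
Since $\alpha=a(\gamma+2\beta)\le2a(1+\beta)$, these inequalities imply
$$\beta\le2\sqrt2\,a+\sqrt2-1.\tag{7.6}$$
The value $a=9/\gamma$ corresponds to $\alpha=9+486/\gamma^2<500/\gamma^2$. So $\alpha\ge500/\gamma^2$ gives $a\ge9/\gamma\ge12$ and $\beta\ge3a$. This contradicts (7.6), because $12(3-2\sqrt2)>2$. By (a), such an $\alpha$ is not subcritical. ∎

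## 8. Proof of Theorem 4

We first show that, for every $\epsilon>0$,
$$\|Q^+(g,h)\|_\infty\le\epsilon\|g\|\,\|h\|_\infty+C_\epsilon\|g\|_\infty\|h\|.\tag{8.1}$$
Write $Q^+(g,h)(v)=\iint b(\cos\vartheta)g(v')h(v_*')\,d\sigma\,dv_*$, where $\vartheta$ is now the angle between $\sigma$ and $v-v_*$. Then
$$|v'-v|=|v_*-v|\sin\tfrac\vartheta2,\qquad|v_*'-v|=|v_*-v|\cos\tfrac\vartheta2.$$
Fix $v$ and $\vartheta$, and average over the azimuth. By rotation invariance about $v$, the images of $dv_*$ are $\sin^{-3}\frac\vartheta2\,dv'$ and $\cos^{-3}\frac\vartheta2\,dv_*'$. For $\vartheta$ near $\pi$, bound $h$ by its supremum and integrate $g$. For the remaining $\vartheta$, do the reverse. This proves (8.1).

In particular, $\|Q(g,g)\|_\infty\le C\|g\|\|g\|_\infty$. So solutions with bounded data stay bounded on finite time intervals.

In self-similar variables, transport multiplies the uniform norm by $e^{3\beta t}$. Together with the unit loss rate, it therefore damps at rate $\varsigma=1-3\beta$. Assume that $\varsigma>0$ and that $\alpha$ is subcritical. If $a<1$, this is automatic, since then $3\beta=\gamma a^2<\frac34$.

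**$G$ is bounded.** Let $\widetilde H$ be the rescaled homogeneous solution whose datum has Fourier transform $e^{-q}$. By Theorem 3, $\widetilde H\to G$ in $L^1$. Write $\widetilde H=\min(G,N)+h$. By (8.1),
$$\|Q^+(\widetilde H,\widetilde H)\|_\infty\le C_{\epsilon,N}+(2\epsilon+C\|h\|)\|\widetilde H\|_\infty.$$
Take $\epsilon=\varsigma/8$. For $N$ large, the coefficient of $\|\widetilde H\|_\infty$ is at most $\varsigma/2$ at all large times. Gronwall's lemma then bounds $\widetilde H$ uniformly in time, and so bounds $G$.

**Convergence and stability.** The difference $h=\widetilde F-G_\theta$ solves the damped transport equation with source $K_{G_\theta}h+Q(h,h)$. For a bounded probability density $H$, (8.1) gives
$$\|K_Hh\|_\infty+2\|Q(h,h)\|_\infty\le(2\epsilon+C\|h\|)\|h\|_\infty+C_\epsilon\|H\|_\infty\|h\|.\tag{8.2}$$
Since $\|h(t)\|\to0$, Gronwall's lemma gives $\|h(t)\|_\infty\to0$.

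The same argument applies to $h=\widetilde F-G$. When $\sup_t\|h\|$ is small, it gives
$$\sup_t\|h\|_\infty\le\|h(0)\|_\infty+C\sup_t\|h\|.$$
With Theorem 3(b), this proves stability.

**Nonzero modes.** Apply (8.2) to the rescaled form of (2.3), with $h=\widetilde f$ and $H=\int\widetilde F\,dx$. This $H$ is now known to be uniformly bounded. The number $\epsilon$ is arbitrary, and $\|f\|=O(e^{-\lambda t})$ for every $\lambda<1$. Hence $\|\widetilde f\|_\infty=O(e^{-\lambda t})$ for every $\lambda<\varsigma$.

**The case $3\beta>1$.** Drop the gain term and use $\rho_F\le1+\|f\|$. This gives
$$F(t)\ge\exp\Big(-t-\int_0^\infty\|f(s)\|\,ds\Big)S(t,0)F_0.$$
Therefore $\|\widetilde F(t)\|_\infty\ge ce^{(3\beta-1)t}\|F_0\|_\infty\to\infty$. ∎
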